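\documentclass[prl,floatfix,twocolumn,amsmath,amssymb]{revtex4}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title{An exact selection rule and the complete set of Hall plateaus in graphene}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hall plateaus that emanate from the Dirac point of graphene carry odd quantum numbers per spin, although the Diophantine equation also allows even ones. We determine which plateaus exist on the honeycomb lattice with hoppings $t_1\ge t_2\ge t_3>0$ and flux $\phi$ per hexagon. A gap is labelled by two integers: its Hall conductivity is $\sigma e^2/h$, and its density measured from half-filling is $\sigma\phi+s$. If $t_1=t_2$, as in unstrained graphene, no gap has both $\sigma$ and $s$ even, at any flux. At every irrational flux this is the only restriction, and all other gaps are open. The gaps with odd $\sigma$ then have total width exactly $4t_3$, and those with $\sigma$ and $s$ even have total width exactly $2(t_1-t_2)$. For $\phi=p/q$ we prove the conjectured bound $|\sigma|<q$, and for $t_1=t_2$ we obtain the Hall conductivity of every second gap from arithmetic alone.
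\end{abstract}

\maketitle

The Hall conductivity of graphene is quantized at odd multiples of $e^2/h$ for each spin\cite{exp}. This sequence follows from the Dirac approximation\cite{GS}, which applies in weak fields. Hasegawa and Kohmoto\cite{HK} kept the honeycomb lattice and applied the Streda formula to its numerically computed spectrum. Near half-filling they could see only odd quantum numbers, and even ones became visible when one of the three bonds was strengthened. Such diagrams cannot tell whether the even plateaus are absent or only very narrow. Hatsugai, Fukui and Aoki\cite{HFA} found that the odd sequence extends to the van Hove energies, and Becker and Han\cite{BH} proved it for the gaps between Landau bands in a weak field. This leaves the gaps inside the Landau bands, which are infinite in number at irrational flux: Becker, Han and Jitomirskaya\cite{BHJ} proved that the spectrum is then a Cantor set of measure zero. The anisotropic lattice was studied in Refs.~\cite{STK,ESKH,GZC}. For flux $p/q$, Agazzi, Eckmann and Graf\cite{AEG} found that the rule which fixes the quantum numbers on the square lattice fails on the honeycomb lattice, and they conjectured that the quantum numbers lie in $(-q,q)$.

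The question whether every allowed gap is open is known as the dry ten martini problem. For the square lattice it was solved by Avila, You and Zhou\cite{AYZ} for unequal hoppings, and recently by Borgnia and Faust\cite{BF} for all hoppings. The latter showed that the maximum of the logarithmic potential in a gap, whose critical points had been considered by Riedel\cite{Riedel}, is monotone in the hopping. Their method has been extended to a quantum walk\cite{BFL} and, by Cavicchioli\cite{Cav}, to the square lattice with diagonal bonds. In both models some gaps close. The second includes the triangular lattice with equal flux in all triangles, but not the honeycomb lattice, whose squared Hamiltonian has fluxes $0$ and $\phi$ in alternate triangles.

In this letter we solve the problem for the honeycomb lattice with arbitrary nearest-neighbor hoppings, which we number so that $t_1\ge t_2\ge t_3>0$. We omit spin and measure the flux $\phi$ per hexagon in flux quanta. Let $\Sigma$ be the spectrum, and let $1+\nu$ be the number of states per unit cell below an energy $E$. If $E$ is in a gap, then
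\begin{equation}
\nu=\sigma\phi+s,\qquad \sigma_{xy}=\sigma\frac{e^2}{h},
\label{label}
\end{equation}
with integers $\sigma$ and $s$. Under small changes of $\phi$ and $t_i$ the gap stays open and keeps its label $(\sigma,s)$\cite{label}. We prove the following four statements.

(i) \emph{If $t_1=t_2$, there is no gap with $\sigma$ and $s$ both even, at any flux.}

(ii) \emph{If $\phi$ is irrational, every label with $|\sigma\phi+s|<1$ that is not excluded by} (i) \emph{belongs to an open gap.}

(iii) \emph{Let $W_{\rm oe}$ be the total width of the gaps with $\sigma$ odd and $s$ even, and define $W_{\rm oo}$ and $W_{\rm ee}$ likewise. If $\phi$ is irrational,}
\begin{equation}
W_{\rm oe}=W_{\rm oo}=2t_3,\qquad W_{\rm ee}=2(t_1-t_2),
\label{widths}
\end{equation}
\emph{and the spectrum has measure $|\Sigma|=4(t_2-t_3)$.}

(iv) \emph{If $\phi=p/q$ in lowest terms, every gap has $|\sigma|<q$.}

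The plateaus that emanate from the Dirac point are those with $s=0$. By (i), their restriction to odd $\sigma$ is exact at all fields in isotropic graphene, and it remains exact when one bond is weakened. By (ii), strengthening one bond by any amount opens all the even plateaus at every irrational flux, so there is no threshold field. In isotropic graphene at irrational flux, each odd $\sigma$ occurs in exactly two gaps and each even $\sigma\neq0$ in exactly one.

We represent the sites by integer triples $x$ with $x_1+x_2+x_3=0$ (sublattice $A$) or $1$ (sublattice $B$). A bond of type $i$ joins $x\in A$ to $x+e_i$. In the symmetric gauge, the matrix element on such a bond is
\begin{equation}
\langle x|H|y\rangle=t_i\,e^{\ii\kappa\omega(x,y)},\qquad \kappa=\frac{\pi\phi}{3},
\end{equation}
where $\omega(x,y)=(x\times y)\cdot(1,1,1)$ is the oriented area, equal to $3$ for a unit cell. For each $c\in B$ the magnetic inversion
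\begin{equation}
(I_c\psi)(x)=e^{\ii\kappa\omega(x,c)}\psi(c-x)
\end{equation}
commutes with $H$ and satisfies $I_c^2=1$. For fixed $c$ and $d\in A$, the products $S_d=I_{c+d}I_c$ are magnetic translations, with
\begin{equation}
S_dS_{d'}=e^{-\ii\kappa\omega(d,d')}S_{d+d'},\qquad I_cS_dI_c=S_{-d}.
\label{transl}
\end{equation}
If $F$ is a real function of $H$, we write $\langle x|F|y\rangle=e^{\ii\kappa\omega(x,y)}F[x,y]$. The symmetries and hermiticity give
\begin{align}
F[x,y]&=F[x+d,y+d]\nonumber\\
&=F[c-x,c-y]=F[y,x]^*.
\label{sym}
\end{align}

Let $\{i,j,l\}=\{1,2,3\}$ with $j<l$. Diagonalizing $S_d$ for $d=e_j-e_l$ decomposes $H$ into chains $H_i(k)$, $0\le k<2\pi$. Their bonds are alternately $t_i$ and $w(k+n\theta)$, where $n$ numbers the cells and
\begin{equation}
w(k)=t_j+t_le^{\ii k},\qquad \theta=2\pi\phi .
\end{equation}
The phases of the bonds in a chain can be gauged away.

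Choose one bond of a chain, of strength $\beta\ge0$, and call its end sites $|\pm\rangle$. Let $m_\pm$ be the Green functions at these sites when the bond is cut, and let $|v\rangle=|+\rangle-|-\rangle$. Inverting a $2\times2$ matrix gives
\begin{align}
\Phi(E)&\equiv1+\beta\langle v|(H_i(k)-E-\ii0)^{-1}|v\rangle\nonumber\\
&=\frac{(1+\beta m_+)(1+\beta m_-)}{1-\beta^2m_+m_-}.
\label{Phi}
\end{align}
The function $\xi=\pi^{-1}\arg\Phi$ is the spectral shift of the rank-one perturbation $\beta|v\rangle\langle v|$. By Krein's theorem\cite{Simon},
\begin{equation}
0\le\xi\le1,\qquad \int\xi(E)\,dE=2\beta .
\label{krein}
\end{equation}
Outside the spectra of both operators, $\xi$ is $0$ or $1$, and it equals the trace of the unperturbed Fermi projection minus the perturbed one.

We first prove the selection rule (i). Let $P$ be the Fermi projection of a gap of $H$. Modulo $2$ there are four classes of $c$. The classes $c\equiv e_i$, $i=1,2,3$, are inversions about bond centers. The class $c\equiv(1,1,1)$, to which we give the index $0$, is the inversion about a hexagon center. For $c$ in class $i$ we define
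\begin{equation}
\eta_i=-\sum_x\langle x|PI_c|x\rangle=-\sum_xP[x,c-x].
\end{equation}
By Eq.~(\ref{sym}) this depends only on the class. The kernel of $P$ is continuous in $\phi$ and decays exponentially, locally uniformly, so $\eta_i$ is finite and continuous in $\phi$. Such traces and their relation to the parity of $\sigma$ are known for general inversion-symmetric systems\cite{inv}. What we add is that nearest-neighbor hopping leaves them only four sets of values.

Put $t_0=0$ and take two classes $i\ne j$ with $t_i\ge t_j$. For $c$ in class $i$ there is a vector $d$, a difference of two of the $e$'s, such that $c+d$ is in class $j$. The two chains $S_d=\pm1$ are invariant under $I_c$. Since $S_d^{\,n}I_c=I_{c+nd}$, the trace of $PI_c$ on them is
\begin{equation}
\sum_{x\ {\rm mod}\ d}\ \sum_n(\pm1)^nP[x,c+nd-x]=-(\eta_i\pm\eta_j).
\label{chaintrace}
\end{equation}
Here translation invariance turns the terms with even $n$ into the full sum for $c$, and those with odd $n$ into the full sum for $c+d$.

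Because $I_c$ exchanges $A$ and $B$, it reflects the chain about the center of a bond. We take the images under $I_c$ of the sites in one half as the basis in the other half. The central bond is then $\beta=\frac12\Tr(HI_c)$, and the calculation in Eq.~(\ref{chaintrace}) with $H$ in place of $P$ gives $\beta=t_i\pm t_j$. The even and odd sectors are the same half-chain with potentials $+\beta$ and $-\beta$ at its end. Adding $\beta|v\rangle\langle v|$ leaves the even sector unchanged and turns the odd sector into a copy of it. Hence $E$ is outside both spectra and $\xi(E)=-\Tr(PI_c)$, that is,
\begin{equation}
\eta_i\pm\eta_j=\xi(E)\in\{0,1\}.
\label{interlace}
\end{equation}
The value is $0$ if $t_i\pm t_j=0$.

Taking $j=0$, we find two cases. Either $\eta_0=\pm\frac12$ and $\eta_1=\eta_2=\eta_3=\frac12$, or $\eta_0=0$ and each $\eta_i$ is $0$ or $1$. In the second case the other pairs give $\eta_1\ge\eta_2\ge\eta_3$ and $\eta_1+\eta_2\le1$. Thus $\eta_2=\eta_3=0$, and $\eta_1=1$ is possible only if $t_1>t_2$. Being discrete, the $\eta_i$ are locally constant in $\phi$.

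To relate them to the label, we move the flux slightly to $M/L^2$, with $L$ large and odd. The integer $M$ can be given either parity without closing the gap. Take $c=e_3$, $a=L(e_1-e_3)$ and $b=L(e_2-e_3)$, and restrict $H$ to the torus $S_a=S_b=1$. Equation~(\ref{transl}) gives $S_a^mS_b^nI_c=(-1)^{Mmn}I_{c+ma+nb}$. Summing as in Eq.~(\ref{chaintrace}), we get on the torus
\[
-\Tr(PI_c)=\eta_1+\eta_2+\eta_3+(-1)^M\eta_0 .
\]
Since $I_c$ has eigenvalues $\pm1$, this integer has the parity of the rank of $P$, which is $L^2(1+s)+\sigma M$. Using both parities of $M$, we obtain
\begin{equation}
\begin{array}{cccc|cc}
\eta_0&\eta_1&\eta_2&\eta_3&\sigma&s\\ \hline
0&0&0&0&\text{even}&\text{odd}\\
1/2&1/2&1/2&1/2&\text{odd}&\text{odd}\\
-1/2&1/2&1/2&1/2&\text{odd}&\text{even}\\
0&1&0&0&\text{even}&\text{even}
\end{array}
\label{table}
\end{equation}
The last row requires $t_1>t_2$. This proves (i).

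We turn to (ii) and let $\phi$ be irrational. Let $D$ be the block of $H$ that maps $A$ to $B$. The label $(0,0)$ is simple (see also Ref.~\cite{ESKH}). In the chain $H_1(k)$, $D$ is $t_1$ times a shift plus a diagonal matrix with entries $w$, and the mean of $\log|w|$ is $\log t_2$. By equidistribution, a product of $n$ consecutive $|w|$ is at most $t_2^ne^{o(n)}$, uniformly in $k$. For $t_1>t_2$ the Neumann series for $D^{-1}$ therefore converges, and there is a gap at $E=0$, with $\nu=0$.

By the symmetry $E\to-E$, it remains to treat $0<\nu<1$. We need a gap of $K=D^\dagger D$, at some $z=E^2$, below which $K$ has $\nu$ states per cell. We follow the strategy of Refs.~\cite{BF,Cav} and use the logarithmic potential
\begin{equation}
\ell(z)=\langle0|\log|K-z|\,|0\rangle ,
\end{equation}
where $|0\rangle$ is the site at the origin. There are three steps. We find $\ell$ on the spectrum, open the gap for small $t_3$, and show that the maximum of $\ell$ in the gap cannot decrease as $t_3$ grows.

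The first step is to show that, for real $z$,
\begin{equation}
\ell(z)\ge\log t_1t_2,\quad\text{with equality on }{\rm spec}\,K .
\label{floor}
\end{equation}
We use the method of Jitomirskaya and Marx\cite{JM}. In the chain $H_3(k)$, where $w=t_1+t_2e^{\ii k}$, the matrix $K$ is tridiagonal. Its diagonal entries are $t_3^2+|w|^2$ and its off-diagonal entries are $t_3w$, evaluated at $k+n\theta$. Its transfer matrix, cleared of denominators, is
\[
T(k)=\begin{pmatrix}z-t_3^2-w(k)w(-k)&-t_3w(\theta-k)\\ t_3w(k)&0\end{pmatrix}.
\]
Let $\gamma(y)$ be the larger Lyapunov exponent of $T(k+\ii y)$. The Thouless formula says that $\gamma(0)=\ell(z)$. It holds also when $w$ has a zero, since for nonreal $z$ the growth of the matrix products is that of the determinants of finite pieces of $K-z$, and both sides are subharmonic in $z$\cite{CS}.

We need two published results, both of which allow $\det T$ to vanish. The first is due to Avila, Jitomirskaya and Sadel\cite{AJS}. For irrational $\phi$ the exponents of an analytic $T$ are continuous in $T$, and $\gamma(y)$ is convex and piecewise linear. Where the two exponents differ, the slopes are integers, and $T$ has a dominated splitting at $y$ if $\gamma$ is linear near $y$. The second is due to Marx\cite{Marx}: a dominated splitting at $y=0$ implies $z\notin{\rm spec}\,K$.

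As ${\rm Im}\,k\to\pm\infty$, $e^{\pm\ii k}T(k)$ tends to a constant matrix with eigenvalues $-t_1t_2$ and $0$. Thus $\gamma(y)-|y|\to\log t_1t_2$, and convexity gives $\gamma(y)\ge\log t_1t_2+|y|$. The sum of the two exponents is the mean of $\log|\det T|$, which by Jensen's formula is at most $2\log t_1t_3+|y|$. Since $t_3\le t_2$, the exponents differ for $y\ne0$. The only slopes are therefore $0$ and $\pm1$, and
\[
\gamma(y)=\max\{\ell(z),\ \log t_1t_2+|y|\}.
\]
If $\ell(z)>\log t_1t_2$, the exponents differ at $y=0$ too, and $\gamma$ is constant near $y=0$. Then $z\notin{\rm spec}\,K$, which proves Eq.~(\ref{floor}).

The second step is degenerate perturbation theory in $t_3=\epsilon$, as was done for other lattices in Refs.~\cite{HKS,Cav}. Put $r=|\sigma|\ge1$, $V=|w|^2$, and
\begin{equation}
k_l=\pi(1-s)+(l-r/2)\theta,\qquad l=0,\dots,r .
\end{equation}
The end points $k_0$ and $k_r$ are $\pm\pi(1-\nu)$ modulo $2\pi$. Hence $V$ takes the same value $V_0$ at both, with opposite nonzero slopes, and $V<V_0$ on a fraction $\nu$ of the circle. We have $w(k_l)=0$ only if $t_1=t_2$ and $k_l\equiv\pi$, which means that $l=r/2$ and $s$ is even. This is the case excluded by (i), so all $w(k_l)$ are nonzero.

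Call the site $n$ resonant if $k+n\theta$ is within $\delta$ of $k_0$ or $k_r$. Resonant sites come in pairs $(n,n+r)$, with $k+n\theta\equiv k_0+\zeta$ and $|\zeta|<\delta$. Since $\phi$ is irrational, we can fix $\delta$ so small that sites in different pairs are more than $r$ apart. We also require that the two windows be disjoint, that $V'$ be bounded away from zero on them, and that all $w(k_l+\zeta)$ be bounded away from zero.

For $z$ near $V_0$, $|V-z|$ is bounded below on the nonresonant sites, and we eliminate these sites by a Neumann series in $\epsilon$. A path of $m$ steps contributes $O(\epsilon^m)$. Up to an error of norm $O(\epsilon^{r+1})$, uniform in $k$, the Schur complement of $K-z$ is therefore a direct sum over the pairs of blocks
\[
\begin{pmatrix}d_0&\Gamma\\ \Gamma^*&d_r\end{pmatrix},\quad
|\Gamma|=\frac{\epsilon^r\prod_{l=0}^{r-1}|w(k_l+\zeta)|}{\prod_{l=1}^{r-1}|V(k_l+\zeta)+\epsilon^2-z|}.
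\]
Here $d_l=V(k_l+\zeta)-z+O(\epsilon^2)$, and the first derivatives of the correction in $\zeta$ and $z$ are also $O(\epsilon^2)$.

Because the two slopes of $V$ are opposite, the implicit function theorem gives a point $(\zeta_\epsilon,z_\epsilon)$ near $(0,V_0)$ where $d_0=d_r=0$. At $z=z_\epsilon$ the entries $d_0$ and $d_r$ have opposite signs, and both are comparable in modulus to $|\zeta-\zeta_\epsilon|$. Dividing the determinant $d_0d_r-|\Gamma|^2$ by the norm, we see that each block has one positive and one negative eigenvalue, both at least a constant times $\epsilon^r$ in modulus. This exceeds the error, so $z_\epsilon\notin{\rm spec}\,K$ for small $\epsilon$.

The elimination is a congruence, and neither it nor the small terms change the density of negative eigenvalues. The nonresonant sites contribute $\nu-\delta/\pi$ to this density and the pairs contribute $\delta/\pi$. The gap thus has filling exactly $\nu$.

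The third step requires a counterpart of the balance identity of Borgnia and Faust. On the square lattice the unwanted terms in that identity vanish one by one. Here we shall see that they cancel between opposite rays. For $z>0$ outside the spectrum of $K$, let
\[
u=(K-z)^{-1}|0\rangle,\quad f=Du,\quad g=u(0),\quad \rho=t_3f(e_3).
\]
Then $D^\dagger f=zu+|0\rangle$. Since $\langle0|\cdot|0\rangle$ is the trace per cell,
\begin{equation}
\frac{\partial\ell}{\partial z}=-g,\qquad
\frac{\partial g}{\partial z}=\|u\|^2,\qquad
t_3\frac{\partial\ell}{\partial t_3}=2\rho .
\label{deriv}
\end{equation}
Equation~(\ref{sym}) shows that $u(-x)=u(x)^*$ on $A$. With $c=y$ it also shows that $f(y)$ is real on $B$.

Let $\Pi$ project onto the double wedge of sites $y\in B$ for which $y_1$ and $y_2$ are both $\ge1$ or both $\le0$. Let primes refer to a second value $z'$, and consider
\begin{align}
C&=\langle D^\dagger\Pi f'|D^\dagger f\rangle-\langle D^\dagger f'|D^\dagger\Pi f\rangle\nonumber\\
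&=(z-z')\langle f'|\Pi|f\rangle+\rho'-\rho .
\label{C}
\end{align}
The second line follows from $DD^\dagger f=zf+D|0\rangle$, because $e_3$ is the only neighbor of the origin in the wedge. It shows that $C$ is real. The first line is a sum over $x\in A$, and $x$ contributes only if some but not all of its neighbors are in the wedge. This happens on the two lines $x_1=0$ and $x_2=0$.

On the first line, at $x=n(e_2-e_3)$ with $n\neq0$,
\[
(D^\dagger f)(x)=e^{-2\ii\kappa n}X_n+e^{\ii\kappa n}Y_n ,
\]
where $X_n=t_1f(x+e_1)$ and $Y_n=t_2f(x+e_2)+t_3f(x+e_3)$ are real. The left side is $zu(x)$, so it is conjugated when $n\to-n$. As $e^{3\ii\kappa n}=e^{\ii\pi\phi n}$ is not real, it follows that
\begin{equation}
X_{-n}=X_n,\qquad Y_{-n}=Y_n .
\end{equation}
The projection $\Pi$ keeps $X_n$ for $n>0$ and $Y_n$ for $n<0$. The real part of the contribution of $x$ to $C$ is therefore
\[
{\rm sgn}(n)\cos(\pi\phi n)\,(X_n'Y_n-Y_n'X_n).
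\]
This is odd in $n$ and absolutely summable, so the two rays cancel. The same holds on the line $x_2=0$, with the indices $1$ and $2$ exchanged and $\kappa\to-\kappa$.

Only the origin is left, and it gives $C=\rho'(1+zg)-\rho(1+z'g')$. Comparing with Eq.~(\ref{C}), we obtain
\begin{equation}
(z-z')\langle f'|\Pi|f\rangle=\rho'zg-\rho z'g' .
\end{equation}
If $g=0$, we divide by $z-z'$, let $z'\to z$, and use Eq.~(\ref{deriv}). The result is
\begin{equation}
t_3\frac{\partial\ell}{\partial t_3}=\frac{2\|\Pi f\|^2}{z\|u\|^2}\ge0
\quad\text{whenever}\quad\frac{\partial\ell}{\partial z}=0 .
\label{mono}
\end{equation}

The three steps are now combined as in Ref.~\cite{BF}. The function $\ell$ is upper semicontinuous in $(t_3,z)$, being the decreasing limit of $\langle0|\log(|K-z|+1/n)|0\rangle$. By Eq.~(\ref{floor}) it tends to $\log t_1t_2$ at the edges of a gap, and by Eq.~(\ref{deriv}) it is strictly concave inside. In the gap opened at $t_3=\epsilon$ it thus has a maximum $\ell_0>\log t_1t_2$.

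Consider the set of points $(t_3,z)$ with $\epsilon\le t_3\le t_2$ such that $z$ is in a gap of filling $\nu$, $g=0$ and $\ell\ge\ell_0$. It is nonempty and bounded. It is also closed: a limit point has $\ell\ge\ell_0$, so by Eq.~(\ref{floor}) it is outside the spectrum, where $g$ is continuous and the filling is locally constant. Suppose that the largest $t_3$ in the set were below $t_2$. Since $\partial g/\partial z>0$, the curve $g=0$ would continue to larger $t_3$, and by Eq.~(\ref{mono}) it would stay in the set. This is a contradiction, and the same argument applies with any smaller upper limit in place of $t_2$. As $\epsilon$ can be arbitrarily small, the gap is open for all $0<t_3\le t_2$. This proves (ii).

The widths in (iii) follow from Eqs.~(\ref{krein}) and (\ref{table}). Sum rules of this kind were used for the bandwidth of the square lattice in Refs.~\cite{width,xi}. Let $\phi$ be irrational. We claim that for every $k$ and every bond of the chain $H_2(k)$,
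\begin{equation}
2\beta=\frac12|\Sigma|+\int_{E\notin\Sigma}\xi(E)\,dE .
\label{sum}
\end{equation}
If $t_1=t_3$, the lattice is isotropic and $|\Sigma|=0$\cite{BHJ}, so this is Eq.~(\ref{krein}). If $t_1>t_3$, the bonds $t_2$ and $|t_1+t_3e^{\ii k}|$ are bounded away from zero. The Lyapunov exponent of the chain per cell is $\ell(E^2)-\log t_1t_2$ by the Thouless formula, and it vanishes on $\Sigma\setminus\{0\}$ by Eq.~(\ref{floor}). Kotani's theorem\cite{Kotani} states that, for almost all $k$ and almost all energies with zero exponent, ${\rm Im}\,m_\pm>0$ and $\beta^2m_+m_-^*=1$. Then $\Phi$ in Eq.~(\ref{Phi}) is purely imaginary and $\xi=\frac12$, which gives Eq.~(\ref{sum}) for almost all $k$. Outside $\Sigma$, $\Phi$ is real and continuous in $k$, and its zeros in $E$ are isolated. By dominated convergence both sides of Eq.~(\ref{sum}) are continuous in $k$, so it holds for all $k$.

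The symmetric chains in Eq.~(\ref{interlace}) with $(i,j)=(2,0)$ and $(1,3)$ belong to the family $H_2(k)$. Reading $\xi$ from Eq.~(\ref{table}), we get
\begin{align*}
W_{\rm oo}+\tfrac12|\Sigma|=W_{\rm oe}+\tfrac12|\Sigma|&=2t_2,\\
W_{\rm ee}+\tfrac12|\Sigma|&=2(t_1-t_3),\\
W_{\rm oo}+W_{\rm oe}+W_{\rm ee}+\tfrac12|\Sigma|&=2(t_1+t_3).
\end{align*}
Solving these equations proves (iii). For equal hoppings $t$ we have $W_{\rm oe}=2t$ at every irrational flux. This is the distance between the van Hove energies $\pm t$, the range in which Ref.~\cite{HFA} found the Dirac sequence in a weak field.

Finally we consider $\phi=p/q$ and the Diophantine equation. A small change of the hoppings does not affect the gap or its label, so we may assume that $w$ has no zero. We also take $E\neq0$. The chain $H_3(k)$ has period $2q$. Removing one site leaves two half-chains, whose eigenvalues are simple. By the bulk-edge correspondence\cite{edge}, the net number of eigenvalues of either half-chain that cross $E$ as $k$ runs from $0$ to $2\pi$ is $\pm\sigma$. Thus each half-chain has the eigenvalue $E$ for at least $|\sigma|$ values of $k$. No $k$ serves both, for then the solution that vanishes at the removed site would decay in both directions, and $E$ would be in $\Sigma$.

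A decaying solution is a Floquet solution, so it vanishes again $2q$ sites away. At each of these values of $k$, the determinant of $H_3(k)-E$ on the $2q-1$ sites in between therefore vanishes. This segment contains $q-1$ bonds $w$, and the determinant is linear in each $|w|^2$. It is thus a trigonometric polynomial in $k$ of degree $q-1$, whose leading coefficient has modulus $|E|(t_1t_2)^{q-1}\neq0$. It has at most $2(q-1)$ zeros, so $|\sigma|\le q-1$. This proves (iv), which contains the conjecture of Ref.~\cite{AEG}.

For the $j$-th gap counted from half-filling, Eq.~(\ref{label}) reads
\begin{equation}
j=\sigma p+sq,\qquad 0<|j|<q .
\label{dio}
\end{equation}
There are two solutions with $|\sigma|<q$. They differ by $(q,-p)$, so they belong to different rows of Eq.~(\ref{table}). For even $j$ one of them has $\sigma$ and $s$ both even. Hence, \emph{if $t_1=t_2$ and $j$ is even, the label of the gap is the unique solution of Eq.~(\ref{dio}) with $|\sigma|<q$ and with $\sigma$ and $s$ not both even.} In particular, for even $n>0$ an open gap with $j=np$ has $\sigma=n-q$, not $\sigma=n$. The rule gives $\sigma=-3,-4,-5$ for $j=2$ at $\phi=\frac15,\frac16,\frac17$, and $\sigma=-3$ for $j=4$ at $\phi=\frac25$. With their mirror images, these are eight of the ten exceptions to the square-lattice rule tabulated in Ref.~\cite{AEG}; the other two have odd $j$.

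For odd $j$, or for $t_1>t_2$, we have no purely arithmetic rule. However, the pair $\eta_1\pm\eta_0$ distinguishes all four rows of Eq.~(\ref{table}), so the signs of $\Phi$ at two momenta determine $\sigma$ in every gap. We have not determined which gaps are open at rational flux.

It is instructive to compare with the square lattice near $\phi=\frac12$. There the plateaus that emanate from the Dirac points have density $\frac12+\sigma(\phi-\frac12)$, which is of the form $\sigma\phi+s$ only for odd $\sigma$\cite{HK}. On the honeycomb lattice arithmetic allows every label $(\sigma,0)$, and the even ones are removed by Eq.~(\ref{interlace}) instead. The odd-integer rule, which Ref.~\cite{HK} saw in the visible gaps of both lattices, is therefore exact in both.

In conclusion, we have found all the Hall plateaus of noninteracting electrons with nearest-neighbor hopping on the honeycomb lattice, at every irrational flux. The only missing ones are those with $\sigma$ and $s$ even when the two strongest bonds are equal, and these are missing at rational flux as well. When the two strongest bonds differ, these plateaus all open at irrational flux, with a total width $2(t_1-t_2)$ that does not depend on the field.

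\begin{thebibliography}{99}
\bibitem{exp} K. S. Novoselov et al., Nature \textbf{438}, 197 (2005); Y. Zhang et al., Nature \textbf{438}, 201 (2005).
\bibitem{GS} V. P. Gusynin and S. G. Sharapov, Phys. Rev. Lett. \textbf{95}, 146801 (2005).
\bibitem{HK} Y. Hasegawa and M. Kohmoto, Phys. Rev. B \textbf{74}, 155415 (2006); arXiv:cond-mat/0603345.
\bibitem{HFA} Y. Hatsugai, T. Fukui and H. Aoki, Phys. Rev. B \textbf{74}, 205414 (2006).
\bibitem{BH} S. Becker and R. Han, arXiv:2004.06189.
\bibitem{BHJ} S. Becker, R. Han and S. Jitomirskaya, Invent. Math. \textbf{218}, 979 (2019); arXiv:1803.00988, Lemma 4.2.
\bibitem{STK} M. Sato, D. Tobe and M. Kohmoto, Phys. Rev. B \textbf{78}, 235322 (2008).
\bibitem{ESKH} K. Esaki, M. Sato, M. Kohmoto and B. I. Halperin, Phys. Rev. B \textbf{80}, 125405 (2009).
\bibitem{GZC} Q. Gao, S. Zhang and W. Chen, arXiv:2605.09974.
\bibitem{AEG} A. Agazzi, J.-P. Eckmann and G. M. Graf, J. Stat. Phys. \textbf{156}, 417 (2014). For a related conjecture see J. E. Avron, O. Kenneth and G. Yehoshua, arXiv:1308.3334.
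\bibitem{AYZ} A. Avila, J. You and Q. Zhou, arXiv:2306.16254.
\bibitem{BF} D. S. Borgnia and M. Faust, arXiv:2112.06869v3 (2026).
\bibitem{Riedel} N. Riedel, arXiv:math/0504088.
\bibitem{BFL} D. S. Borgnia, M. Faust and L. Li, arXiv:2610.42120.
\bibitem{Cav} R. Cavicchioli, arXiv:2612.17491.
\bibitem{label} D. J. Thouless, M. Kohmoto, M. P. Nightingale and M. den Nijs, Phys. Rev. Lett. \textbf{49}, 405 (1982); P. Streda, J. Phys. C \textbf{15}, L717 (1982); J. Bellissard, Commun. Math. Phys. \textbf{160}, 599 (1994); E. Prodan and H. Schulz-Baldes, \emph{Bulk and Boundary Invariants for Complex Topological Insulators} (Springer, 2016).
\bibitem{Simon} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed. (AMS, 2005), Chap. 11.
\bibitem{inv} S. G. Walters, J. London Math. Soc. \textbf{51}, 589 (1995); T. L. Hughes, E. Prodan and B. A. Bernevig, Phys. Rev. B \textbf{83}, 245132 (2011).
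\bibitem{JM} S. Jitomirskaya and C. A. Marx, Commun. Math. Phys. \textbf{316}, 237 (2012).
\bibitem{CS} W. Craig and B. Simon, Duke Math. J. \textbf{50}, 551 (1983).
\bibitem{AJS} A. Avila, S. Jitomirskaya and C. Sadel, J. Eur. Math. Soc. \textbf{16}, 1915 (2014).
\bibitem{Marx} C. A. Marx, Nonlinearity \textbf{27}, 3059 (2014).
\bibitem{HKS} B. Helffer, P. Kerdelhu\'e and J. Sj\"ostrand, M\'em. Soc. Math. France \textbf{43} (1990).
\bibitem{width} D. J. Thouless, Phys. Rev. B \textbf{28}, 4272 (1983); J. Avron, P. van Mouche and B. Simon, Commun. Math. Phys. \textbf{132}, 103 (1990).
\bibitem{xi} F. Gesztesy and B. Simon, Acta Math. \textbf{176}, 49 (1996).
\bibitem{Kotani} B. Simon, Commun. Math. Phys. \textbf{89}, 227 (1983); G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices} (AMS, 2000), Chap. 5.
\bibitem{edge} Y. Hatsugai, Phys. Rev. Lett. \textbf{71}, 3697 (1993); J. Kellendonk, T. Richter and H. Schulz-Baldes, Rev. Math. Phys. \textbf{14}, 87 (2002).
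\end{thebibliography}

\end{document}
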